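\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\emphdef}[1]{\textbf{\textit{#1}}}
\newcommand{\lk}{\operatorname{lk}}

\title{Packing Curves That Cross at Most $k$ Times on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A $k$-system on a surface $S$ is a set of pairwise non-homotopic primitive curves, any two of which cross at most $k$ times. We prove that if $S$ has Euler characteristic $\chi<0$, then a $k$-system has at most $(C(k+1)|\chi|)^{k+1}$ curves, where $C$ is an absolute constant. For every fixed $k$, the largest $k$-system of simple closed curves on a closed surface of genus $g$ thus has size $\Theta(g^{k+1})$. This settles, up to a factor depending only on $k$, a problem going back to Juvan, Malni\v{c}, and Mohar [JCTB 1996].

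The best earlier bound, due to Greene [GAFA 2019], is larger by a factor $\log g$. Aougab and Gaster [2025] removed this factor for $k=1$. Our bound holds for every $k$. It also allows curves with arbitrarily many self-crossings, arcs, and non-orientable surfaces.

We adapt the strategy by which Dubois [ESA 2024] puts curves in minimal position: we puncture the surface without creating crossings, so that the curves become walks in a small graph. The main new ingredient is a choice of this graph for which every walk visits every vertex only $O(k)$ times. We then count the walks by the places where they split from one another.
\end{abstract}

\section{Introduction}

\paragraph*{The problem}
Let $S$ be a compact surface. A \emphdef{curve} on $S$ is a closed curve, or an arc with endpoints on the boundary $\partial S$. A \emphdef{$k$-system} is a finite set of curves in general position such that:
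\begin{itemize}
\item every closed curve is primitive, and no arc is homotopic into $\partial S$;
\item no two curves are homotopic;
\item any two distinct curves cross at most $k$ times.
\end{itemize}
Nothing is required of the self-crossings. We ask how large a $k$-system can be when $k$ is fixed and $S$ grows. In the classical form of the question, $S$ is the closed orientable surface of genus $g$ and the curves are simple. The first condition then just says that they are non-contractible.

\paragraph*{Previous works}
Juvan, Malni\v{c}, and Mohar~\cite{jmm} introduced the problem, and proved that the size of a $k$-system of simple curves is bounded in terms of $k$ and $S$. The case $k=1$ is known as the question of Farb and Leininger. For this case Malestein, Rivin, and Theran~\cite{mrt} gave a quadratic lower bound and an exponential upper bound. The first polynomial bounds are due to Przytycki~\cite{przytycki}, who solved the problem for simple arcs:

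\begin{theorem}[Przytycki, 2015]\label{thm:przytycki}
Fix $k$. On an orientable surface with boundary of Euler characteristic $\chi<0$, every $k$-system of simple arcs has size $O(|\chi|^{k+1})$, and the exponent is optimal.
\end{theorem}

His proof compares arcs that leave a boundary component next to each other, so it does not apply directly to closed curves. For those, his bounds were improved by Aougab, Biringer, and Gaster~\cite{abg}, and then by Greene~\cite{greene}, who used a probabilistic reduction to Theorem~\ref{thm:przytycki}:

\begin{theorem}[Greene, 2019]\label{thm:greene}
Fix $k$. On the closed orientable surface of genus $g\geq 2$, every $k$-system of simple closed curves has size $O(g^{k+1}\log g)$.
\end{theorem}

The known constructions have size $\Omega(g^{k+1})$. Aougab and Gaster~\cite{ag} closed the gap in the first non-trivial case:

\begin{theorem}[Aougab, Gaster, 2025]\label{thm:ag}
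On an orientable surface of Euler characteristic $\chi<0$, every $1$-system of simple closed curves has size $O(|\chi|^2)$.
\end{theorem}

To our knowledge the gap has remained open for every $k\geq 2$. Curves with self-crossings appear in a related problem of Pach, Tardos, and T\'oth~\cite{ptt}, on plane drawings of multigraphs with $n$ vertices and no two homotopic edges. When edges cross themselves and each other at most $k$ times, Gir\~ao, Illingworth, Scott, and Wood~\cite{gisw} bounded the number of edges by $2^{O(n(k+1))}$. For monotone drawings and fixed $k$ they obtained the tight bound $O(n^{k+1})$.

Our method comes from an algorithmic line of work. Dubois~\cite{dubois} represents curves on a closed surface by reduced closed walks in a reducing triangulation~\cite{cdd}, and proves that puncturing every face of the triangulation does not change their intersection number. A question about curves on a closed surface thereby becomes a question about walks in a thickened graph of size $O(g)$. He answers it with an algorithm of Fulek and T\'oth~\cite{ft}, which repeatedly splits the walks that use a common edge according to where they go next.

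\paragraph*{Our results}
We remove the logarithm from Theorem~\ref{thm:greene} for every $k$, and we drop the assumptions of simplicity and orientability:

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $k\geq 0$ and every compact connected surface $S$ of Euler characteristic $\chi<0$, every $k$-system on $S$ has at most $(C(k+1)|\chi|)^{k+1}$ curves.
\end{theorem}

The proof is elementary. It does not use Theorems~\ref{thm:przytycki}--\ref{thm:ag}, whose upper bounds it implies. Together with variants of the known constructions, it determines the order of growth:

\begin{corollary}\label{cor:tight}
Fix $k\geq 1$. Assume that $S$ is closed, or that $S$ is non-orientable, or that $k$ is even. As $|\chi(S)|\to\infty$, the largest $k$-system of simple closed curves on $S$ has size $\Theta(|\chi(S)|^{k+1})$.
\end{corollary}

Some assumption is needed, since two closed curves on a planar surface cross an even number of times. We do not determine the order of growth for odd $k$ on general orientable surfaces with boundary, nor the best dependence of the constant on $k$. Theorem~\ref{thm:main} also applies to graph drawings:

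\begin{corollary}\label{cor:drawings}
Fix $k$. Consider a multigraph with $n\geq 2$ vertices drawn in general position in the plane. Assume that no edge can be deformed into another without passing over a vertex, and that any two distinct edges cross at most $k$ times. Then there are $O(n^{k+1})$ edges.
\end{corollary}

\paragraph*{Overview of the paper}
Section~\ref{sec:preliminaries} recalls how crossings are read from walks in a graph $M$, when the curves lie in a neighborhood of $M$ called its patch system. Like Dubois, we want to move the curves into the patch system of a small graph without creating crossings. However, our count also needs the walks to pass through each vertex a bounded number of times. No graph fixed in advance, such as a reducing triangulation, can ensure this: a homeomorphism of $S$ maps a $k$-system to a $k$-system, and can make the walks arbitrarily long. In Section~\ref{sec:graph} we therefore build the graph from the curves themselves:

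\begin{proposition}\label{prop:graph}
Let $S$ be a surface with non-empty boundary and Euler characteristic $-x<0$. Let $\Gamma$ be a $k$-system on $S$. There is a graph $M$ embedded on $S$, with at most $315x$ edges and maximum degree at most three, with the following property. After discarding at most $27x$ curves of $\Gamma$, one can move the others by homotopy into the patch system $\Sigma$ of $M$ so that:
\begin{enumerate}
\item any two of them still cross at most $k$ times;
\item each is homotopic in $\Sigma$ to a walk without spur that visits every vertex of $M$ at most $12k+6$ times.
\end{enumerate}
\end{proposition}

In Section~\ref{sec:bounds} we count the walks. Each walk is charged to the vertex where it splits from the last walk that accompanies it. Two different walks that reach such a vertex can be continued so as to cross once more. Fixing the vertex, at the cost of a factor $O(kx)$, thus lowers the number of available crossings by one. This induction is a discrete counterpart of Przytycki's induction on ``slits''~\cite{przytycki}. The bound on the number of visits takes over the role that the endpoints of the arcs play in his proof.

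\section{Preliminaries}\label{sec:preliminaries}

Surfaces are compact and connected. They may be non-orientable and may have boundary.

\subsection{Curves}

Closed curves lie in the interior of $S$, and arcs meet $\partial S$ exactly at their endpoints. A curve is identified with its reversal. Homotopies of closed curves are free. Homotopies of arcs may slide the endpoints along $\partial S$, unless stated otherwise. A closed curve is \emphdef{primitive} if it is not homotopic to the $m$-th power of a closed curve for any $m\geq 2$. In particular it is not contractible. Curves are in \emphdef{general position} if they have finitely many intersections and self-intersections, all of which are transverse double points in the interior of $S$.

\subsection{Walks and patch systems}

A \emphdef{walk} in a graph is a non-empty sequence of consecutive directed edges, read cyclically for a \emphdef{closed walk}. We write $|u|$ for the number of edges of $u$. A \emphdef{spur} is a directed edge immediately followed by its reversal. A closed walk is primitive if it is not a repetition of a shorter one. The \emphdef{subwalks} of a closed walk are the finite subwalks of its infinite periodic repetition, so they may be longer than the closed walk itself.

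Let $M$ be a graph embedded on $S$ that meets $\partial S$ only at vertices of degree one. As in~\cite{cdd,dubois}, the \emphdef{patch system} $\Sigma$ of $M$ is a regular neighborhood of $M$, divided into one disk per vertex by one segment across each edge. A curve of $S$ that lies in $\Sigma$ determines a walk in $M$, by the segments it crosses. Deleting spurs does not change the homotopy class in $\Sigma$. A closed curve gives a closed walk, and an arc gives a walk between vertices of degree one.

\subsection{Links}

Assume that $M$ has maximum degree at most three. Let $z$ be a walk without spur whose first and last vertices have degree three. Carry a local orientation of $\Sigma$ along $z$. Of the two directed edges that can precede $z$ without spur, one arrives from the left and the other from the right. Of the two that can follow $z$, one leaves to the left and the other to the right.

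Let $u$ and $u'$ be walks without spur, closed or not. A \emphdef{link} between $u$ and $u'$ consists of a subwalk $azb$ of $u$ and a subwalk $a'zb'$ of $u'$ or of its reversal, where $a\neq a'$ and $b\neq b'$ are directed edges, and where $a$ and $b$ lie on opposite sides of $z$. Links at different positions are distinct, positions in a closed walk being taken modulo its length. A link is determined by the positions of the first edge of $z$ in $u$ and in $u'$.

Let $\lk(u,u')$ be the number of links. It is symmetric, and unchanged by reversing either walk. For walks that are not closed, passing to subwalks cannot increase it. The following fact is classical, see Cohen and Lustig~\cite{cl}. Appendix~\ref{app:links} contains a proof covering arcs and non-orientable surfaces.

\begin{lemma}\label{lem:links}
Let $c$ and $c'$ be two curves of a $k$-system that lie in $\Sigma$, and let $u$ and $u'$ be their walks without spur. Then $\lk(u,u')\leq k$.
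\end{lemma}

\section{A patch system adapted to the curves}\label{sec:graph}

This section proves Proposition~\ref{prop:graph}, whose notation we keep. Cutting a surface along the curves of a system is an old device~\cite{jmm}. We carry it on until every curve enters every region only $O(k)$ times.

\subsection{Cuts}

We cut $S$ repeatedly, and we discard curves of $\Gamma$ along the way. The word ``curve'' refers to the curves not yet discarded. The components obtained so far are the \emphdef{pieces}; initially $S$ is the only piece. A \emphdef{cut} is a simple arc of a piece, in general position with respect to the curves and to the earlier cuts.

Cutting along it creates four \emphdef{corners}, two at each endpoint. When a cut ends on an earlier cut, it creates corners only on the bank from which it arrives. The corners of a piece divide its boundary into \emphdef{sides}. Every side is contained in a single cut or in $\partial S$. Inside a piece $P$, the curves appear as closed curves and as arcs of $P$. We call these arcs \emphdef{strands}.

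A path in $P$ with both endpoints on $\partial P$ is \emphdef{essential} if it is not homotopic, with fixed endpoints, to a path in $\partial P$. If a concatenation of such paths is essential, then so is one of them. Every piece other than a disk contains an essential path.

\begin{lemma}\label{lem:cut}
Let $P$ be a piece that is not a disk. Assume that no closed curve lying in $P$ is homotopic in $P$ into $\partial P$. Then $P$ has an essential simple arc that every curve, with at most two exceptions, crosses at most $4k$ times.
\end{lemma}

\begin{proof}
Consider the essential paths of the form $\alpha\mu\beta$, where each of $\alpha$ and $\beta$ is constant or is a subpath of a strand, and where $\mu$ is in general position with respect to the curves and avoids their crossings. Choose one for which the interior of $\mu$ crosses the strands as few times as possible.

Suppose that the interior of $\mu$ crosses a strand at a point $p$, and split $\mu=\mu_1\mu_2$ at $p$. Let $\sigma$ follow this strand from $p$ to $\partial P$. Then $\alpha\mu\beta$ is homotopic to the concatenation of $\alpha\mu_1\sigma$ and $\sigma^{-1}\mu_2\beta$. One of these two paths is essential, which contradicts our choice. So the interior of $\mu$ crosses no strand.

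If it crosses no closed curve either, let $\eta=\alpha\mu\beta$. Otherwise let $\mu_0$ be the part of $\mu$ up to its first crossing with a closed curve $\gamma$, and let $\eta=(\alpha\mu_0)\gamma(\alpha\mu_0)^{-1}$. This path is essential, since $\gamma$ is not homotopic into $\partial P$. In both cases, the image of $\eta$ is a finite graph $Y$ contained in the union of at most two curves and of a path whose interior avoids all curves. Every other curve therefore meets $Y$ in at most $2k$ points.

Choose a spanning forest of $Y$ in which each tree contains exactly one point of $\partial P$, its root. Every edge outside the forest defines a path that goes from a root to this edge, traverses it, and returns to a root through the forest. The path $\eta$ is homotopic to a concatenation of these paths and their reversals, so one of them is essential. It is either a simple arc, or a simple path followed by a simple cycle and by the reversal of the same path. A small perturbation makes it an essential simple arc that runs at most twice along each edge of $Y$. Each of the other curves crosses this arc at most $4k$ times.
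\end{proof}

\subsection{Proof of Proposition~\ref{prop:graph}}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
We subdivide $S$ in three rounds, and we derive $M$ from the dual of the subdivision.

\emph{First round: making the pieces disks.} As long as some piece $P$ is not a disk, do the following. Discard the closed curves that lie in $P$ and are homotopic in $P$ into $\partial P$. Cut $P$ along the arc of Lemma~\ref{lem:cut}, and discard the exceptional curves of that lemma.

Give weight $0$ to a disk, and weight $1-2\chi(P)\geq 1$ to any other piece $P$. A cut increases the total Euler characteristic by one, and an essential arc that separates its piece does not cut off a disk. So every cut decreases the total weight by at least one. The number $t_1$ of cuts in this round is thus at most $2x+1\leq 3x$.

A primitive closed curve homotopic into a boundary circle of a piece is homotopic to that circle. Each such circle therefore accounts for at most one discarded curve. There are at most $x+2$ circles initially, and every cut creates at most two new ones. Including the exceptional curves, this round discards at most $x+2+4t_1$ curves. Afterwards no closed curve lies inside a piece, since none is contractible.

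\emph{Second round: removing the long strands.} A strand in a disk $P$ is \emphdef{long} if each of the two paths of $\partial P$ between its endpoints contains at least three corners. As long as there is a long strand, discard the curve it belongs to, and cut along a simple arc with the same endpoints contained in the image of the strand. Every other curve crosses this cut at most $k$ times.

Such a cut replaces a disk with $c\geq 6$ corners by two disks with $c_1,c_2\geq 5$ corners, where $c_1+c_2=c+4$. It preserves the sum of $\max(0,c-4)$ over the pieces, which is at most $4t_1$ at the start of the round. This sum bounds the number of pieces with at least five corners, and that number grows by one with each cut. So this round makes at most $4t_1$ cuts.

In total we have made $t\leq 5t_1\leq 15x$ cuts, and discarded at most $x+2+8t_1\leq 27x$ curves. Let $\lambda=4k+2$. Every curve crosses every cut at most $4k$ times, and has at most two endpoints on $\partial S$. Hence the strands of any one curve have at most $\lambda$ endpoints on any one side.

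\emph{Third round: dividing the large pieces into sectors.} A piece with at most six corners contains at most $3\lambda$ strands of each curve. We leave it as it is.

Identify a piece with $c\geq 7$ corners with a round disk on which the corners are equally spaced. Replace every strand by the straight chord with the same endpoints. Two chords cross only if their endpoints alternate, in which case the two strands crossed before. So this homotopy does not increase the number of crossings between any two curves. Divide the disk into $c$ sectors by the radii that end at the corners.

No strand is long, so each chord is contained in at most three consecutive sectors and misses the center. A chord that enters the sector of a side $\sigma$ enters it once, and has an endpoint on $\sigma$ or on the side just before $\sigma$. Thus every curve passes through every sector at most $2\lambda$ times. An arbitrarily small perturbation restores general position without changing these counts.

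\emph{The graph.} Call \emphdef{cells} the sectors and the undivided pieces. They are disks, and every curve passes through every cell at most $3\lambda=12k+6$ times. Call \emphdef{nodes} the $2t$ endpoints of the cuts and the centers of the divided pieces. The nodes divide the cuts and $\partial S$ into $3t$ segments. There are also at most $4t$ radii, since there are $4t$ corners.

Let $M_0$ have one vertex in each cell, one edge across each radius and each segment of a cut, and one pendant edge leading to each segment of $\partial S$. Then $M_0$ has at most $7t$ edges. Removing small neighborhoods of the nodes from $S$ leaves a patch system $\Sigma$ of $M_0$, which contains all the curves.

Finally, replace every vertex of degree $d>3$ by a tree with $d-2$ vertices of degree three, drawn inside its cell. The resulting graph $M$ has at most $21t\leq 315x$ edges, and $\Sigma$ is still a regular neighborhood of it. Each passage of a curve through a cell becomes a simple path in the corresponding tree. So the walk of each curve visits every vertex of $M$ at most $12k+6$ times. Deleting the spurs preserves this bound.
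\end{proof}

\section{The bounds}\label{sec:bounds}

In Sections~\ref{sec:pencils} and~\ref{sec:walks}, $M$ is an embedded graph of maximum degree at most three with at most $D$ directed edges, and $B,D\geq 1$ are integers. All walks are without spur. When the head of a directed edge $e$ has degree three, the two directed edges that can follow $e$ are its \emphdef{continuations}. Every walk is a prefix and a suffix of itself.

\subsection{Walks with a common first edge}\label{sec:pencils}

In this section no walk is closed.

\begin{lemma}\label{lem:split}
Let $v_1$ and $v_2$ be walks with the same last edge $e$, neither of which is a suffix of the other. Assume that $e$ has two continuations $b$ and $b'$. Then
\[
\max\bigl(\lk(v_1b,v_2b'),\ \lk(v_1b',v_2b)\bigr)\geq \lk(v_1,v_2)+1 .
\]
\end{lemma}

\begin{proof}
Let $z$ be the longest common suffix of $v_1$ and $v_2$. It is preceded by an edge $a_1$ in $v_1$ and by an edge $a_2\neq a_1$ in $v_2$. One of the two continuations, say $b$, lies on the side of $z$ opposite to $a_1$. Then $a_1zb$ and $a_2zb'$ form a link between $v_1b$ and $v_2b'$. It uses the last edges of these walks, so it is distinct from the links inherited from $v_1$ and $v_2$.
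\end{proof}

A \emphdef{pencil} is a finite set of walks with the same first edge, none of which is a prefix of another, and each of which uses every directed edge at most $B$ times.

\begin{lemma}\label{lem:pencil}
Let $j\geq 0$. If any two distinct walks of a pencil $W$ have fewer than $j$ links, then $|W|\leq (2BD)^j$.
\end{lemma}

\begin{proof}
We use induction on $j$. If $j=0$, then $W$ cannot contain two walks. Assume that $j\geq 1$ and $W\neq\emptyset$, and let $f$ be the common first edge.

The prefixes of the walks of $W$ form a rooted tree whose leaves are the walks of $W$, and in which every prefix has at most two children. So exactly $|W|-1$ prefixes have two children. Call them \emph{branching}. The \emph{type} of a branching prefix $v$ is the pair $(e,m)$, where $e$ is the last edge of $v$, and $m$ is the number of occurrences of $f$ in $v$ plus the number of occurrences of $e$ in $v$. Since $2\leq m\leq 2B$, there are at most $(2B-1)D$ types.

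Let $v_1\neq v_2$ be branching prefixes of the same type $(e,m)$. If $v_1$ were a suffix of $v_2$, then $v_2$ would have more occurrences of $f$ than $v_1$, and at least as many occurrences of $e$. If $v_1$ were a prefix of $v_2$, then $v_2$ would have more occurrences of $e$, and at least as many occurrences of $f$. Hence neither of $v_1,v_2$ is a prefix or a suffix of the other.

By Lemma~\ref{lem:split}, the continuations $b,b'$ of $e$ can be named so that $\lk(v_1b,v_2b')>\lk(v_1,v_2)$. As $v_1$ and $v_2$ are branching, $v_1b$ and $v_2b'$ are prefixes of walks $w_1,w_2\in W$. We have $w_1\neq w_2$, since neither of $v_1,v_2$ is a prefix of the other. Therefore
\[
\lk(v_1,v_2)\leq \lk(w_1,w_2)-1<j-1 .
\]
The reversals of the branching prefixes of a given type thus form a pencil to which the induction hypothesis applies. We obtain $|W|\leq 1+(2B-1)D(2BD)^{j-1}\leq (2BD)^j$.
\end{proof}

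\subsection{Systems of walks}\label{sec:walks}

\begin{proposition}\label{prop:walks}
Let $U$ be a finite set of walks, pairwise distinct up to reversal and cyclic permutation. Assume that each of them is a primitive closed walk or a walk between vertices of degree one, and visits every vertex at most $B$ times. If any two distinct walks of $U$ have at most $k$ links, then
\[
|U|\leq D+6D(B+1)(2BD)^k .
\]
\end{proposition}

\begin{proof}
Say that a walk \emph{occurs} in $u\in U$ if it is a subwalk of $u$ or of the reversal of $u$.

\emph{Where a walk splits from the others.} Direct each $u\in U$, and choose a starting position if $u$ is closed. Some initial subwalk of $u$ occurs in no other member of $U$. Indeed, if $u$ joins vertices of degree one, then $u$ itself has this property. If $u$ is closed, then every long enough initial subwalk has it, since distinct primitive closed walks have distinct periodic repetitions.

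Consider the shortest such initial subwalk. It is a single edge for at most $D$ members of $U$, which we set aside. For every other $u$, write it as $wb$, where $b$ is its last edge, and let $e$ be the last edge of $w$. By minimality, $w$ occurs in some $u'\in U\setminus\{u\}$, which we call the \emph{partner} of $u$ (it may have been set aside). The head of $e$ does not have degree one, so this occurrence of $w$ is followed in $u'$ by an edge $b'$. We have $b'\neq b$, since $wb$ occurs only in $u$. So $b$ and $b'$ are the two continuations of $e$.

The walk $w$ may wind several times around $u$ or $u'$. To avoid counting a link twice, we let $v$ be the suffix of $w$ of length $\min(|w|,|u|,|u'|)$. Then $v$ uses every directed edge at most $B$ times. If $v=w$, let $m=0$. Otherwise, one of $u,u'$ is a closed walk of length $|v|$. In that case $v$ starts and ends at the head of $e$, and $w$ is a suffix of $\cdots vvv$. We then let $m\in\{1,\dots,B\}$ be the number of edges of $v$ that have the same head as $e$.

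Join every $u$ that was not set aside to its partner. Every subgraph of the resulting graph on $U$ has at most as many edges as vertices, and so has a vertex of degree at most two. Hence $U$ can be colored with three colors so that no walk has the color of its partner. The \emph{type} of $u$ consists of $e$, $b$, $m$, and the color of $u$. There are at most $6D(B+1)$ types. It remains to show that at most $(2BD)^k$ walks have any given type.

Let $u_1\neq u_2$ have the same type. We use the indices $1$ and $2$ for the objects associated with them.

\emph{Neither of $v_1,v_2$ is a suffix of the other.} If $w_1$ were a suffix of $w_2$, then $w_1b$ would occur in $u_2$, which is excluded. By symmetry, neither of $w_1,w_2$ is a suffix of the other. This settles the case $m=0$. Let $m\geq 1$. If $v_1=v_2$, then $w_1$ and $w_2$ are both suffixes of $\cdots v_1v_1v_1$, so one is a suffix of the other, a contradiction. If $v_1$ is a proper suffix of $v_2$, then the edge of $v_2$ just before this suffix has the same head as $e$. Then $v_1$ and $v_2$ give different values of $m$, again a contradiction.

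\emph{We have $\lk(v_1,v_2)<k$.} By Lemma~\ref{lem:split}, and up to exchanging the indices, we have $\lk(v_1,v_2)<\lk(v_1b,v_2b')$. The walk $v_1b$ occurs in $u_1$, and $v_2b'$ occurs in the partner $u_2'$ of $u_2$. So every link between $v_1b$ and $v_2b'$ gives a link between $u_1$ and $u_2'$. The common part $z$ of such a link lies inside both $v_1$ and $v_2$. Since $|v_1|\leq|u_1|$ and $|v_2|\leq |u_2'|$, distinct positions in $v_1$ and $v_2$ remain distinct in $u_1$ and $u_2'$. Hence distinct links remain distinct. Finally $u_1\neq u_2'$, because $u_1$ has the color of $u_2$. Therefore $\lk(v_1b,v_2b')\leq\lk(u_1,u_2')\leq k$.

Thus the members of $U$ of a given type have pairwise distinct walks $v$, whose reversals form a pencil in which any two walks have fewer than $k$ links. By Lemma~\ref{lem:pencil} there are at most $(2BD)^k$ of them.
\end{proof}

\subsection{Systems of curves}

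\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be a $k$-system on $S$. If $S$ is closed, remove from it a small open disk away from the curves. Then $\Gamma$ is still a $k$-system, since a homotopy in the new surface is also a homotopy in the old one. In all cases we now have a surface with boundary, of Euler characteristic $-x$, where $1\leq x\leq 2|\chi|$.

Apply Proposition~\ref{prop:graph}, and let $U$ consist of the walks of the curves that are not discarded. These walks are non-empty and pairwise distinct up to reversal and cyclic permutation, and the closed ones are primitive. Indeed, a failure of any of these properties would give a homotopy in $\Sigma\subset S$ that the definition of a $k$-system forbids. By Lemma~\ref{lem:links}, any two of them have at most $k$ links. So Proposition~\ref{prop:walks} applies with $B=12k+6$ and $D=630x$. As $B\geq 6$, we get
\[
|\Gamma|\leq 27x+D+6D(B+1)(2BD)^k\leq 8BD\,(2BD)^k\leq (8BD)^{k+1}.
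\]
Since $8BD\leq 8\cdot 12(k+1)\cdot 1260|\chi|$, one may take $C=2^{17}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drawings}]
Take a large disk containing the drawing, and remove a small open disk around every vertex. The resulting surface has Euler characteristic $1-n$. The edges become pairwise non-homotopic arcs, at most $n$ of which are homotopic into the boundary. The others form a $k$-system, to which we apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Lower bounds}

The constructions below combine the example of Przytycki for arcs~\cite{przytycki} with the quadratic example of Malestein, Rivin, and Theran~\cite{mrt}. We include them for completeness and claim no novelty for them.

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bound is Theorem~\ref{thm:main}. For the lower bound, take a rectangle $R$ with $r$ vertical \emph{walls}, each consisting of $q+1$ small holes. The $q$ segments between consecutive holes of a wall are its \emph{gaps}. Attach one or several bands joining the right side of $R$ to its left side, and call the resulting surface $P$.

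For every choice of a band and of one gap per wall, draw a simple closed curve as follows. It passes through the chosen gaps from left to right, and is straight between consecutive walls. It then goes straight to its band, runs through it, and goes straight to the first wall. Curves that use the same band do not cross between the last wall and the far end of the band. Thus two curves cross at most $r$ times if they use the same band, and at most $r+1$ times otherwise. We use three variants.
\begin{itemize}
\item If $k$ is even, take $r=k+1$ and one untwisted band. Two closed curves in an annulus cross an even number of times, so our curves cross at most $k$ times. There are $q^{k+1}$ curves.
\item If $k$ is odd and $S$ is non-orientable, take $r=k+1$ and one twisted band. Two one-sided curves in a M\"obius band cross an odd number of times, so our curves cross at most $k$ times. There are $q^{k+1}$ curves.
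\item If $k$ is odd and $S$ is closed and orientable of genus $g$, take $r=k$ and $h=2\lfloor g/2\rfloor$ untwisted bands, whose ends come in opposite vertical orders on the two sides of $R$. Two curves using different bands meet $\partial R$ in alternating points, so they cross an odd number of times, hence at most $k$ times. There are $hq^k$ curves.
\end{itemize}
The surface $P$ is respectively a sphere, a projective plane, or an orientable surface of genus $h/2$, with at most $r(q+1)+2$ holes. The surface $S$ is a connected sum of at least $|\chi(S)|/2$ tori, projective planes, and disks. So for some $q=\Theta(|\chi(S)|)$, we can embed $P$ in $S$ so that no component of the complement is a disk.

The curves are pairwise non-homotopic in $P$, since they are told apart by the parities of their crossings with the gaps and with one arc across each band. They are primitive in $P$, since each crosses some gap exactly once. Discard the $O(|\chi(S)|)$ curves homotopic into $\partial P$. The others remain primitive and pairwise non-homotopic in $S$. Indeed, each of their classes fixes exactly one vertex of the tree dual to the lifts of $\partial P$ in the universal cover of $S$, so its roots, and the elements conjugating it to another such class, lie in $\pi_1(P)$. As $k\geq 1$, we are left with a $k$-system of size $\Omega(|\chi(S)|^{k+1})$.
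\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:links}}\label{app:links}

\begin{proof}[Proof of Lemma~\ref{lem:links}]
The universal cover of $\Sigma$ is a thickening of a tree, and adding the ends of this tree turns it into a closed disk. A lift of a non-contractible closed curve, or of an arc, joins two points of the boundary of this disk, which we call its extremities. We identify two lifts of a closed curve that differ by a shift of a whole number of periods. The lifts of $c$ correspond to the lifts of $u$, and corresponding lifts lead to the same ends or leaves of the tree. The same holds for $c'$ and $u'$.

A link between $u$ and $u'$ determines a pair formed by a lift of $u$ and a lift of $u'$, up to deck transformations. These two lifts share a lift of the common part $z$ of the link. In a tree, two walks without spur share at most one maximal segment. So distinct links determine pairs of lifts that no deck transformation relates.

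By the definition of a link, the two lifts exchange sides along their common segment. Hence the extremities of the corresponding lifts of $c$ and $c'$ alternate on the boundary of the disk, and these lifts intersect. Any such intersection projects to a crossing between $c$ and $c'$. Conversely, a crossing between $c$ and $c'$ determines the pair of lifts through it, up to deck transformations. So distinct links give distinct crossings, of which there are at most $k$.
\end{proof}

\end{document}
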